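\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\AP}{\mathrm{AP}}
\newcommand{\SL}{\mathrm{SL}}

\title{Szemer\'edi's theorem inside continued fraction fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_S$ be the set of irrationals in $(0,1)$ whose partial quotients all lie in $S\subset\N$. Let $\delta$ be its Hausdorff dimension and $\mu$ its conformal measure. We prove that Szemer\'edi's theorem for $k$-term progressions holds inside $K_S$ once $\delta$ exceeds a constant $\delta_k<1$. For every $\rho>0$, each subset of $\mu$-measure at least $\rho$ contains a $k$-term arithmetic progression with common difference at least $c(k,S,\rho)>0$. If $S$ is finite, the progressions in such a subset form a set of positive and finite Hausdorff measure in dimension $2-k(1-\delta)$. The proof has two parts. One extends Kaufman's Fourier decay theorem to Gowers norms of any given order. The other is a transference principle for singular measures whose hypotheses do not depend on $\rho$.
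\end{abstract}

\maketitle

\section{Introduction}

Szemer\'edi \cite{Sz} proved that sets of integers of positive upper density contain arithmetic progressions of every length. By an averaging argument of Varnavides \cite{Va}, this is equivalent to a statement about the unit interval: a set of Lebesgue measure at least $\rho$ contains a $k$-term progression with common difference at least $c(k,\rho)>0$. A \emph{relative} Szemer\'edi theorem draws the same conclusion for dense subsets of a sparse ambient set. The best known example is the theorem of Green and Tao \cite{GT08}, in which the ambient set is the primes.

Continued fractions supply the classical sparse subsets of the interval. Write $a_1(x),a_2(x),\ldots$ for the partial quotients of an irrational $x\in(0,1)$, and for $S\subset\N$ put
\[K_S=\{x\in(0,1)\setminus\mathbb Q\colon a_n(x)\in S\text{ for all }n\},\qquad\delta=\dim_{\rm H}K_S.\]
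Nakajima and Takahasi \cite{NT} proposed to connect density combinatorics with the dimension theory of continued fractions. They constructed sets of maximal dimension among the numbers with distinct digits, such that the digits of each point contain prescribed dense sets, and hence progressions. See \cite{GOQZ,NT2,NTW} for further developments. In these works the progressions consist of integers, namely digits of one number. We take the fractal itself as the ambient set, and ask whether its dense subsets contain progressions.

\subsection{Statements of results and their consequences}

There are three main results, Theorems~\ref{main}, \ref{decay} and \ref{transfer}. The first is deduced from the other two.

\subsubsection{First main result}
Let $g_a(y)=1/(a+y)$. If $\delta>1/2$, then $K_S$ carries a unique Borel probability measure $\mu=\mu_S$ such that
\[\mu(g_a(B))=\int_B|g_a'|^\delta\,d\mu\qquad(a\in S,\ B\subset K_S\text{ Borel}).\]
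This is the \emph{conformal measure} \cite{MU}. For finite $S$ it is the normalized Hausdorff measure $\mathcal H^\delta|_{K_S}$, and it gives mass $\asymp r^\delta$ to balls of radius $r\le1$ centered on $K_S$. For $A\subset\R$ put
\[\AP_k(A)=\{(x,h)\in\R^2\colon h\ne0,\ x,x+h,\ldots,x+(k-1)h\in A\}.\]
We write $\mathcal H^\beta_\infty$ for Hausdorff content.

\begin{thm}[Szemer\'edi's theorem in $K_S$]\label{main}
For every $k\ge3$ there is $\delta_k\in(1-1/k,1)$ with the following property. Let $S\subset\N$ be finite or infinite with $\delta=\dim_{\rm H}K_S>\delta_k$, and let $\rho>0$. There is $c=c(k,S,\rho)>0$ such that for every Borel set $A\subset K_S$ with $\mu_S(A)\ge\rho$:
\begin{itemize}
\item[(a)] $A$ contains a $k$-term arithmetic progression with common difference at least $c$;
\item[(b)] if $S$ is finite and $\beta=2-k(1-\delta)$, then
\[\mathcal H^\beta_\infty(\AP_k(A))\ge c\quad\text{and}\quad\mathcal H^\beta(\AP_k(K_S))<\infty.\]
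\end{itemize}
\end{thm}

The case $S=\N$ of (a) is Szemer\'edi's theorem, which we use in the proof. For every other $S$ the set $K_S$ has Lebesgue measure zero.

\subsubsection{Bounded partial quotients}
Let $K_N=K_{\{1,\ldots,N\}}$. Jarn\'ik \cite{Ja} showed that $\dim_{\rm H}K_N=1-O(1/N)$, so Theorem~\ref{main} gives the following.

\begin{cor}
Let $k\ge3$, let $N$ be large in terms of $k$, and put $\delta=\dim_{\rm H}K_N$. For every Borel set $A\subset K_N$ with $\mathcal H^\delta(A)>0$,
\[0<\mathcal H^{2-k(1-\delta)}(\AP_k(A))<\infty.\]
\end{cor}

Thus the codimensions of the $k$ conditions $x+jh\in K_N$ add exactly. This is what the independence heuristic in \cite[Section~2]{BFS} predicts.

\subsubsection{Sparse sets of integers}
For finite $S$ and $q\in\N$, the set
\[K_S(q)=\{n\in\Z\colon\operatorname{dist}(n/q,K_S)\le1/q\}\]
has $\asymp q^\delta$ elements. It satisfies a relative Szemer\'edi theorem in the usual sense.

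\begin{cor}\label{integers}
Let $S$ be finite with $\delta>\delta_k$, and let $\rho>0$. There is $c>0$ such that for all large $q$, every $B\subset K_S(q)$ with $\#B\ge\rho\,\#K_S(q)$ contains at least $cq^{2-k(1-\delta)}$ nontrivial $k$-term progressions.
\end{cor}

\subsubsection{Second main result}
Fix a function $\varphi$ obtained by convolving $\frac14 1_{[-2,2]}$ with a smooth even probability density supported in $[-1,1]$. Then $\varphi$ is supported in $[-3,3]$, equals $1/4$ on $[-1,1]$, and satisfies $\sum_{n\in\Z}\varphi(x-n)=1$. Put
\[\varphi_T(x)=T\varphi(Tx),\qquad\psi_T=\varphi_{2T}-\varphi_T,\qquad\psi=\psi_1.\]
The function $\mu*\psi_T$ is the part of $\mu$ at scale $1/T$. The Gowers norms $U^s$ are recalled in Section~\ref{gowers}.

\begin{thm}[decay of Gowers norms]\label{decay}
For every $s\ge2$ there are $C_s,\eta_s>0$ such that, whenever $\delta=\dim_{\rm H}K_S\ge3/4$,
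\[\|\mu_S*\psi_T\|_{U^s(\R)}\le C_sT^{2(1-\delta)-\eta_s}\quad\text{for all }T\ge1.\]
\end{thm}

The exponent is negative when $\delta$ is close to $1$ in terms of $s$. For $s=2$ this is an averaged form of polynomial Fourier decay, a phenomenon found for continued fractions by Kaufman \cite{Ka} and extended to Gibbs measures by Jordan and Sahlsten \cite{JS}. Fourier decay does not control the count of progressions of length four or more.

\subsubsection{Third main result}
Fix $s\ge2$. A Borel measure $\lambda$ on $\R$ of mass at most one is called \emph{$(C,\varepsilon,\eta)$-uniform} if
\[\lambda(J)\le C|J|^{1-\varepsilon}\text{ for all intervals }J,\qquad\|\lambda*\psi_T\|_{U^s(\R)}\le CT^{-\eta}\text{ for all }T\ge1.\]
An invertible affine map preserves uniformity. It changes $C$ by a factor that is bounded when the ratio of the map is bounded above and below. If $I$ is an interval with $\mu(I)>0$, the \emph{blow-up} of $\mu$ on $I$ is the image of $\mu|_I/\mu(I)$ under the increasing affine map from $\overline I$ onto $[0,1]$.

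\begin{thm}[transference for singular measures]\label{transfer}
For every $k\ge3$ there is $s\ge2$ such that for all $C\ge1$ and $\eta\in(0,1]$ there is $\varepsilon>0$ with the following property. Let $\mu$ be a $(C,\varepsilon,\eta)$-uniform probability measure on $[0,1]$. Suppose that for each $r>0$ it is carried by countably many disjoint subintervals of length less than $r$ on which its blow-ups are $(C,\varepsilon,\eta)$-uniform. Then for every $\rho>0$ there is $c>0$ such that each Borel set of $\mu$-measure at least $\rho$ contains a $k$-term progression with common difference at least $c$.
\end{thm}

\subsection{Earlier work and the role of the density}

Large dimension and Fourier decay do not by themselves force progressions \cite{Sh}. {\L}aba and Pramanik \cite{LP} found three-term progressions under quantitative Frostman and Fourier decay hypotheses; see also \cite{CS}. Carnovale \cite{Ca} obtained longer progressions, also in subsets of positive measure, under a hypothesis of higher-order Fourier decay. His theorem is the closest predecessor of Theorem~\ref{transfer}. We know of no earlier verification of such a higher-order hypothesis for a singular measure coming from continued fractions.

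Shmerkin and Suomala \cite{SS} treated fractal percolation on the line. They computed the dimension of the set of progressions, and showed that all subsets of positive measure contain $k$-term progressions exactly when the dimension exceeds $1-1/(k-1)$. For missing-digit sets in an integer base whose digit set contains a $k$-term progression, the analogue of Theorem~\ref{main}(a) follows from the density Hales--Jewett theorem \cite{FK}. These arguments need randomness or linearity, and $K_S$ has neither. Broderick, Fishman and Simmons \cite[Theorem~2.1]{BFS} proved that the longest progression in $K_N$ has length $\gg N/\log N$ and $\ll N^2$. Their result concerns the whole of $K_N$, not its subsets.

In Theorem~\ref{main} the threshold $\delta_k$ does not depend on $\rho$, while $c$ is the same for all sets of measure at least $\rho$. The relative Szemer\'edi theorems of \cite{CFZ,GT08} do not give this, because they need the ambient measure to become more pseudorandom as $\rho$ decreases. Our measure is fixed.

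The threshold we obtain is very close to $1$, and we do not determine the best one. The upper bound of \cite{BFS} shows that any valid threshold is at least $1-O(k^{-1/2})$. Our method says nothing about the sets of dimension at most $1/2$ studied in \cite{NT}, and it gives no explicit value of $c$.

\subsection{Outline of proofs of the main results}

The preparation has three steps.
\begin{itemize}
\item {\bf Step 1} (Section~\ref{horo}): expanding horocycles on the modular surface equidistribute jointly along any system of pairwise independent linear forms, with a power saving.
\item {\bf Step 2} (Section~\ref{decaysec}): near a point $x$, the shape of $\mu$ is read off from a point on such a horocycle. By Step~1, the shapes at the vertices of a cube are nearly independent. Averaging over translations and dilations of one shape gives Theorem~\ref{decay}.
\item {\bf Step 3} (Sections~\ref{inverse} and \ref{discrete}): for functions dominated by a uniform measure, the count of progressions is controlled by correlations with nilsequences.
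\end{itemize}
To prove Theorem~\ref{transfer}, we project a putative counterexample onto the nilsequences in $L^2(\mu)$. A nilsequence is also defined on the gaps of the fractal, so the ordinary Szemer\'edi theorem applies to it. Its local count of progressions varies continuously, so the resulting lower bound remains valid on the fractal. We then pass to a short interval on which the approximation is accurate.

Step~1 adapts Furstenberg's induction for weakly mixing systems \cite{Fu}; effective arguments of this kind for horocycle flows appear in \cite{KR,Ve}. Averaging over dilations goes back to Kaufman \cite{Ka}. Step~3 adapts the weighted Cauchy--Schwarz argument of \cite{GT08} and the densification method of \cite{CFZ,DK}. The projection onto nilsequences is modelled on the arithmetic regularity lemma \cite{GTreg}.

\subsection{Structure of the paper}
Section~2 collects background. Section~3 carries out the three steps and proves Theorem~\ref{decay}. Section~4 proves the remaining results. Appendix~A derives the continuity property of nilsequences that we need.

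\section{Preliminaries}

Section~\ref{conformal} describes the blow-ups of the conformal measure. Sections~\ref{gowers} and \ref{nil} state the results from additive combinatorics that we use.

\subsection{Conformal measures on fundamental intervals}\label{conformal}
For a word $w=(a_1,\ldots,a_n)$ put $g_w=g_{a_1}\circ\cdots\circ g_{a_n}$ and $I_w=g_w([0,1])$. Let $p_n/q_n$ denote the convergents, and let $\pi_\theta(y)=y/(1+\theta y)$. Then
\[g_w(y)=\frac{p_n+p_{n-1}y}{q_n+q_{n-1}y}=\frac{p_n}{q_n}+\frac{(-1)^n}{q_n^2}\,\pi_{q_{n-1}/q_n}(y).\]
The measure $\mu|_{I_w}$ equals $(g_w)_*(|g_w'|^\delta\mu)$ if $w\in S^n$, and is zero otherwise. Define
\[\mu_\theta=(\pi_\theta)_*(|\pi_\theta'|^\delta\mu)\qquad(0\le\theta\le1).\]
Each $\mu_\theta$ has mass in $[1/4,1]$, and $\mu_0=\mu$. For $w\in S^n$, the blow-up of $\mu$ on $I_w$ is a normalized affine image of some $\mu_\theta$, with ratio of absolute value in $[1,2]$.

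\begin{lem}\label{frostman}
Let $\delta\ge3/4$ and $\alpha=2\delta-1$. With absolute implied constants, for all intervals $J$ and all $X>0$,
\[\mu_\theta(J)\ll|J|^\alpha,\qquad\int_{|\xi|\le X}|\widehat{\mu_\theta}(\xi)|^2\,d\xi\ll X^{1-\alpha}.\]
\end{lem}

\begin{proof}
The second bound is a standard consequence of the first \cite[Section~3.8]{Ma}. For the first we may take $\theta=0$ and $J\subset[0,1]$ closed and nondegenerate. Since $\frac14q_n^{-2}\le|g_w'|\le q_n^{-2}$ and $\alpha\le\delta$, a bound $\mu(J)\le C|J|^\alpha$ passes from $J$ to $g_w(J)$ with constant $4C$.

We have $\mu([0,r])\le\sum_{a+1\ge1/r}a^{-2\delta}\ll r^\alpha$. Applying $g_1$ gives the bound for intervals containing $1$. Applying $g_a$ then gives it for subintervals of $I_a$ that contain an endpoint of $I_a$. An interval $J$ containing some point $1/a$ consists of at most two such subintervals and of whole intervals $I_{a'}$. The latter have total mass $\ll\int_Jx^{2\delta-2}dx\ll|J|^\alpha$. Finally, for general $J$, let $w$ be the longest word with $J\subset I_w$. Then $g_w^{-1}(J)$ contains some point $1/a$.
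\end{proof}

\subsection{Gowers norms and linear forms}\label{gowers}
Throughout, $p$ is a large prime, $\Z_p=\Z/p\Z$ is identified with $\{0,\ldots,p-1\}$, and $\E$ denotes an average. For real $f$ on $\R$,
\[\|f\|_{U^s(\R)}^{2^s}=\int_{\R\times\R^s}\prod_{\iota\in\{0,1\}^s}f(x+\iota\cdot y)\,dx\,dy.\]
For complex $f$ one conjugates the factors with $|\iota|$ odd. On $\Z_p$ the integral is replaced by an average. For $s\ge2$ these are norms, invariant under translations and under multiplication by characters. On $\Z_p$ they increase with $s$.

A \emph{system} is a tuple $\Psi=(L_1,\ldots,L_m)$ of nonzero, pairwise non-proportional integer linear forms in $d$ variables. Put
\[\Lambda_\Psi(f_1,\ldots,f_m)=\E_{v\in\Z_p^d}\prod_if_i(L_iv).\]
We write $\Lambda_\Psi(f)$ when all $f_i$ equal $f$, and $\Lambda_k$ for the system $\Psi_k=(x+jh)_{0\le j<k}$. The generalized von Neumann inequality \cite{GT10,GTreg} states that for $s\ge m$, any $i$, and $p$ large in terms of $\Psi$,
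\begin{equation}\label{gvn}
|\Lambda_\Psi(f_1,\ldots,f_m)|\le\|f_i\|_{U^s}\prod_{j\ne i}\|f_j\|_\infty.
\end{equation}

We use Szemer\'edi's theorem in Varnavides' form. For $\rho>0$ there is $v_k(\rho)>0$ such that, for large $n$, every $F\colon\Z\to[0,1]$ supported in an interval of $n$ integers with $\sum F\ge\rho n$ satisfies
\begin{equation}\label{varn}
\sum_{x,h\in\Z}\prod_{j=0}^{k-1}F(x+jh)\ge v_k(\rho)n^2.
\end{equation}

\subsection{Nilsequences}\label{nil}
Fix $k$. A \emph{nilsequence} is a function $n\mapsto F(g^nx)$ on $\Z$, where $G/\Gamma$ is a nilmanifold of step at most $2^k-1$, $g\in G$, $x\in G/\Gamma$, and $F$ is real and Lipschitz. A family of nilsequences has \emph{bounded complexity} if it uses finitely many nilmanifolds and the functions $F$ have bounded supremum and Lipschitz norms.

Shifts, sums, products and truncations preserve bounded complexity. If $W$ is Lipschitz on $[0,1]$, then $W(n/p)$ agrees on $\{0,\ldots,p-1\}$ with a nilsequence whose complexity is bounded in terms of the Lipschitz norm of $W$. We need two theorems.

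\begin{itemize}
\item[(N1)] Let $f\colon\Z_p\to[-1,1]$ satisfy $\|f\|_{U^{2^k}}\ge\gamma$. Then $\E fF\gg_\gamma1$ for a nilsequence $F$ with $|F|\le1$ and complexity bounded in terms of $\gamma$ \cite[Theorem~1.3]{GTZ}.
\item[(N2)] Let $f\colon\Z_p\to\R$ be supported in $(p/4,3p/4)$ with $\E|f|\le2$. If $|\E fF|\ge\gamma$ for a nilsequence $F$, then $\|f\|_{U^{2^k}}$ is bounded below in terms of $\gamma$ and the complexity of $F$ \cite[Corollary~11.6]{GT10}.
\end{itemize}
The cited statements use Gowers norms on an interval. These are comparable to the cyclic norms for functions supported in an interval of length less than $p/2$. For (N1), cut $\Z_p$ into three such intervals and approximate their indicators by Lipschitz functions.

The next lemma is proved in Appendix~A.

\begin{lem}\label{continuity}
Let $\mathcal U$ be a non-principal ultrafilter on the primes, and let $F_p\colon\Z\to[0,1]$ be nilsequences of bounded complexity. Along $\mathcal U$, the functions
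\[F_p(\lfloor px\rfloor)\quad\text{and}\quad\prod_{j=0}^{k-1}F_p(\lfloor px\rfloor+j\lfloor ph\rfloor)\]
converge weak-$*$ in $L^\infty$ to continuous functions $\overline F$ on $[-1,1]$ and $\overline F_k$ on $[-1,1]^2$. If $|x|<1$ and $\overline F(x)>\rho$, then $\overline F_k(x,0)\ge v_k(\rho)$.
\end{lem}

\section{The three steps}

Sections~\ref{horo} and \ref{decaysec} concern continued fractions. Sections~\ref{inverse} and \ref{discrete} are independent of them and apply to any uniform measure.

\subsection{Horocycles along linear forms (Step 1)}\label{horo}
Let $X=\SL_2(\Z)\backslash\SL_2(\R)$, with its invariant probability measure. Put
\[\mathsf u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
z(x)=\SL_2(\Z)\begin{pmatrix}1&0\\-\theta&1\end{pmatrix}\mathsf u(x)\begin{pmatrix}Q^{-1}&0\\0&Q\end{pmatrix},\]
where $Q\ge1$ and $\theta\in[0,1]$. All estimates below are uniform in $\theta$. Note that
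\[z(x+hQ^{-2})=z(x)\mathsf u(h).\]

We consider real functions in $\R+C_c^\infty(X)$. Let $\|f\|_\ell$ be the largest supremum norm of a derivative of $f$ of order at most $\ell$ along a fixed basis of left-invariant vector fields. Then $\|ff'\|_\ell\ll\|f\|_\ell\|f'\|_\ell$ and $\|f(\cdot\,\mathsf u(h))\|_\ell\ll(1+|h|)^{2\ell}\|f\|_\ell$. There are $\ell\in\N$ and $\kappa_1\in(0,1)$ such that, for $W\in C_c^\infty(\R)$,
\begin{align}
\int_Xf(z\mathsf u(h))f(z)\,dz&=\Big(\int f\Big)^2+O\big((1+|h|)^{-\kappa_1}\|f\|_\ell^2\big),\label{mixing}\\
\int W(x)f(z(x))\,dx&=\int W\int f+O_W\big(Q^{-\kappa_1}\|f\|_\ell\big).\label{equi}
\end{align}
These are the decay of matrix coefficients and the effective equidistribution of expanding horocycles. See \cite[Theorem~2.1]{KM} for the first. The second follows, after a partition of unity, from \cite[Theorem~2.3]{KM}, whose proof gives the stated dependence on $f$.

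\begin{pro}\label{joint}
For each $m$ there is $\kappa_m>0$ such that, for every system $(L_1,\ldots,L_m)$ and every $W\in C_c^\infty(\R^d)$,
\[\int W(v)\prod_{i=1}^mf_i(z(L_iv))\,dv=\int W\prod_{i=1}^m\int f_i+O\Big(Q^{-\kappa_m}\prod_{i=1}^m\|f_i\|_\ell\Big).\]
The implied constant depends only on $W$ and the system.
\end{pro}

\begin{proof}
The case $m=1$ is \eqref{equi}. Let $m\ge2$ and $\|f_i\|_\ell\le1$. The induction hypothesis handles the constant part of $f_m$, so assume $\int f_m=0$. Call the integral $\mathcal I$.

Choose $e\in\R^d$ with $L_1e=0$ and $L_me\ne0$. Substitute $v+hQ^{-2}e$ for $v$ and average over $h\in[0,H]$, where $1\le H\le Q$. This gives
\[\mathcal I=\int W(v)f_1(z(L_1v))\,\E_h\prod_{i=2}^mf_i\big(z(L_iv)\mathsf u(hL_ie)\big)\,dv+O(HQ^{-2}).\]
Take $W_1\in C_c^\infty(\R^d)$ with $W_1\ge|W|$. By Cauchy--Schwarz,
\[\mathcal I^2\ll H^2Q^{-4}+\E_{h,h'}\int W_1(v)\prod_{i=2}^mf_{i,h,h'}(z(L_iv))\,dv,\]
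where $f_{i,h,h'}(z)=f_i(z\mathsf u(hL_ie))f_i(z\mathsf u(h'L_ie))$. We have $\|f_{i,h,h'}\|_\ell\ll H^{4\ell}$ and $|f_{i,h,h'}|\le1$. By \eqref{mixing}, $|\int f_{m,h,h'}|\ll(1+|h-h'|)^{-\kappa_1}$. The induction hypothesis now yields
\[\mathcal I^2\ll H^2Q^{-4}+H^{-\kappa_1}+H^{4\ell m}Q^{-\kappa_{m-1}}.\]
Take $H$ to be a small power of $Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{decay} (Step 2)}\label{decaysec}
We prove the following stronger bound, with a constant that depends only on $s$:
\begin{equation}\label{decaytheta}
\|\mu_\theta*\psi_T\|_{U^s(\R)}\ll T^{2(1-\delta)-\eta_s}\qquad(0\le\theta\le1,\ T\ge1).
\end{equation}
Put $\Delta=\mu_\theta*\psi_T$, $m=2^s$, $\alpha=2\delta-1$ and $M=T^{1-\alpha}=T^{2(1-\delta)}$. Lemma~\ref{frostman} gives $|\Delta|\ll M$, so we may assume $T$ is large. For a small $\kappa=\kappa(s)>0$, set
\[D=\lfloor T^\kappa\rfloor,\quad H=D^{2m+2},\quad R=D^3H,\quad\tau=R^{-3},\quad Q=(T/R)^{1/2}.\]
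We shall show that $\|\Delta\|_{U^s}^m\ll M^m/D$. This gives \eqref{decaytheta} with $\eta_s=\kappa/m$.

\smallskip
\noindent\emph{Local coordinates.}
For a word $w$ of length $n$, put $\tilde q_i=q_i+\theta p_i$ and $\sigma=(-1)^n$. Then $q_i\le\tilde q_i\le2q_i$ for $i\ge0$, and
\begin{equation}\label{twisted}
\pi_\theta(g_w(y))=\frac{p_n}{\tilde q_n}+\frac{\sigma}{\tilde q_n^2}\,\pi_{\tilde q_{n-1}/\tilde q_n}(y).
\end{equation}
Consider all words over $\N$ with $\tilde q_{n-1}\le Q<\tilde q_n$. The intervals $P_w=\pi_\theta(I_w)$ partition $P=\pi_\theta([0,1])$ up to a countable set. For $x$ in the interior of $P_w$ define
\[\zeta(x)=(a,b,t)=\Big(\frac{\tilde q_n}Q,\ -\frac{\sigma\tilde q_{n-1}}Q,\ Q^2\Big(x-\frac{p_n}{\tilde q_n}\Big)\Big).\]
Then $a>1$, $0<|b|\le1$ and $|t|\le1$. Multiply the matrix defining $z(x)$ on the left by
$\left(\begin{smallmatrix}q_n&-p_n\\-\sigma q_{n-1}&\sigma p_{n-1}\end{smallmatrix}\right)\in\SL_2(\Z)$. The result is
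\begin{equation}\label{coords}
z(x)=\SL_2(\Z)\begin{pmatrix}a&at\\b&bt+1/a\end{pmatrix}.
\end{equation}
In these coordinates, Haar measure is a constant multiple of $da\,db\,dt$.

Tile $\Omega=[1,D]\times[-1,1]^2$ by cubes of side $\tau$. For such a cube $B$, take a smooth bump function of $(a,b,t)$ that majorizes $1_B$ and is supported in the concentric cube of side $2\tau$. Sum it over $\SL_2(\Z)$ to obtain $f_B\in C_c^\infty(X)$. Then $\int f_B\ll\tau^3$. Also $\|f_B\|_\ell\ll\tau^{-O(1)}$. Indeed, the sum has $D^{O(1)}$ nonzero terms at each point, and the invariant vector fields have coefficients polynomial in $a^{\pm1},b,t$.

Write $L_\iota(x,y)=x+\iota\cdot y$ for $\iota\in\{0,1\}^s$. If $\kappa$ is small enough, then \eqref{coords} and Proposition~\ref{joint} give
\begin{equation}\label{nonconc}
\operatorname{Leb}\{v\colon\zeta(L_\iota v)\in B_\iota\text{ for all }\iota\}\ll\tau^{3m}+Q^{-\kappa_m}\tau^{-O(m)}\ll\tau^{3m}
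\end{equation}
for any cubes $B_\iota$ of the tiling.

\smallskip
\noindent\emph{The local shape of $\Delta$.}
Call $x\in P_w$ \emph{good} if $a\le D$ and $x$ is at distance greater than $(H+3)/T$ from the endpoints of $P_w$. Let $Z$ be the set of points within $(H+3)/T$ of $P$ that are not good.

If $a>D$, then $\pi_\theta^{-1}(x)$ is within $2/(q_{n-1}DQ)$ of a fraction with denominator $q_{n-1}\le Q$. Such points have total length $\ll1/D$. There are at most $2D^2Q^2$ intervals $P_w$ with $a\le D$. Hence
\begin{equation}\label{bad}
\operatorname{Leb}(Z)\ll D^{-1}+D^2H/R\ll D^{-1}.
\end{equation}

Let $x\in P_w$ be good. If $w$ has a digit outside $S$, then $\Delta(x+h/T)=0$ for all $h\in[0,H]$. Otherwise \eqref{twisted} gives $\Delta(x+h/T)=V(\zeta(x),h)$ for all $h\in[0,H]$, where
\[V(\zeta,h)=T(aQ)^{-2\delta}\int\psi(h+Rt-\sigma Ra^{-2}y)\,d\mu_{|b|/a}(y),\qquad\sigma=-\operatorname{sgn}b.\]
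On $\Omega$, Lemma~\ref{frostman} gives
\[|V|\ll T(aQ)^{-2\delta}(a^2/R)^\alpha\le M.\]
Writing the integral in terms of $\mu$ and differentiating, we also get $|\nabla_\zeta V|\ll RTQ^{-2\delta}\le R^2M$ off the plane $b=0$. So $V(\cdot,h)$ varies by $O(M/R)$ on each cube, away from that plane.

\smallskip
\noindent\emph{Cancellation.}
We claim that for every measurable $Y\colon[0,H]\to[-1,1]$,
\begin{equation}\label{cancel}
\int_\Omega\big|\E_{h\in[0,H]}Y(h)V(\zeta,h)\big|\,d\zeta\ll DMH^{-1/2}.
\end{equation}
Extend $Y$ by zero and put $\Phi(\zeta)=\int Y(h)V(\zeta,h)\,dh$. Plancherel's theorem in $t$ gives
\[\int_\R\Phi^2\,dt=RQ^{4-4\delta}a^{-4\delta}\int|\widehat Y(\xi)|^2|\widehat\psi(\xi)|^2\,\big|\widehat{\mu_{|b|/a}}(R\xi/a^2)\big|^2\,d\xi.\]
For each sign of $b$, use the variables $a$ and $\theta'=|b|/a\in[0,1]$, so that $da\,db=a\,da\,d\theta'$. The substitution $y=a^{-2}$ and Lemma~\ref{frostman} give
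\[\int_1^Da^{1-4\delta}|\widehat{\mu_{\theta'}}(R\xi/a^2)|^2\,da\le D\int_0^1|\widehat{\mu_{\theta'}}(R\xi y)|^2\,dy\ll D|R\xi|^{-\alpha}.\]
Since $\widehat\psi(0)=0$, the function $|\widehat\psi(\xi)|^2|\xi|^{-\alpha}$ is bounded. Moreover $R^{1-\alpha}Q^{4-4\delta}=M$. Therefore $\int_\Omega\Phi^2\ll DMH$. As $\Omega$ has volume $O(D)$ and $M\ge1$, Cauchy--Schwarz proves \eqref{cancel}.

\smallskip
\noindent\emph{Conclusion.}
By translation invariance,
\[\|\Delta\|_{U^s}^m=\int\E_{h\in[0,H]}\prod_\iota\Delta(L_\iota v+h/T)\,dv.\]
The integrand vanishes unless each $L_\iota v$ is good or lies in $Z$. In particular $v$ ranges over a bounded set. By \eqref{bad}, the $v$ with some $L_\iota v\in Z$ contribute $O(M^m/D)$. By \eqref{nonconc} and the bound on the variation of $V$, the remaining $v$ contribute
\[\ll\int_{\Omega^m}\Big|\E_h\prod_\iota V(\zeta_\iota,h)\Big|\prod_\iota d\zeta_\iota+\frac{D^mM^m}R.\]
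Fix all the $\zeta_\iota$ but one and apply \eqref{cancel}. The last expression is then $\ll D^mM^m(H^{-1/2}+R^{-1})\ll M^m/D$. \qed

\subsection{An inverse theorem for unbounded functions (Step 3)}\label{inverse}
From now on fix
\[k\ge3,\qquad m_0=2^{k+2},\qquad s=m_02^{m_0},\qquad0<\eta\le1,\qquad0<\varepsilon\le\frac\eta{2s}.\]
Implied constants may depend on $k$ and $\eta$, but not on $\varepsilon$ or $p$. A function $f$ on $\Z_p$ is \emph{$B$-regular of level $J$} if
\[f=\sum_{j\ge J}f^{(j)},\qquad\|f^{(j)}\|_\infty\le B2^{\varepsilon j},\qquad\|f^{(j)}\|_{U^s}\le B2^{-\eta j}.\]
For fixed $p$ the series converges absolutely. If $f$ is real, the terms may be taken real. We omit the level when $J=0$.

\begin{lem}\label{forms}
Let $\Psi$ have $m\le s$ forms. If $f_1,\ldots,f_m$ are $B$-regular and one of them has level $J$, then $|\Lambda_\Psi(f_1,\ldots,f_m)|\ll_B2^{-\eta J/4}$.
\end{lem}

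\begin{proof}
Expand each $f_i$. In each term apply \eqref{gvn} to a factor of largest index $n$. The total is at most $B^m\sum_{n\ge J}(n+1)^m2^{(m\varepsilon-\eta)n}$.
\end{proof}

\begin{lem}\label{strong}
Let $\Psi$ have $m\le m_0$ forms, and let $\omega\ge0$ be $B$-regular. Let $f_1,\ldots,f_m$ be real, with $f_1$ $B$-regular of level $J$ and $|f_i|\le\omega$ for $i\ge2$. Then
\[|\Lambda_\Psi(f_1,\ldots,f_m)|^{2^{m-1}}\ll_B2^{-\eta J/4}.\]
\end{lem}

\begin{proof}
For $2\le i\le m$ choose $e_i\in\Z^d$ with $L_ie_i=0$ and $L_je_i\ne0$ for $j\ne i$. Replace $v$ by $v+\sum_{i\ge2}y_ie_i$ and average over the $y_i\in\Z_p$.

Apply Cauchy--Schwarz for $i=2,\ldots,m$ in turn. Before step $i$ the average has the form $\E[P\,\E_{y_i}P']$. Here $P$ is the product of the copies of $f_i$, which do not involve $y_i$, and $P'$ is the product of all other factors. Let $P_\omega$ be $P$ with $\omega$ in place of $f_i$. Then
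\[|\E[P\,\E_{y_i}P']|^2\le\E[P_\omega]\cdot\E[P_\omega(\E_{y_i}P')^2].\]
Expanding the square duplicates $y_i$ and gives the average for the next step.

Every average that occurs is taken along a system of at most $m2^{m-1}\le s$ forms. Indeed, forms that come from different $L_j$ have non-proportional $v$-parts. Two forms that come from the same $L_j$ have the same $v$-part and involve different $y$-variables. By Lemma~\ref{forms}, each factor $\E[P_\omega]$ is $O_B(1)$. The final average contains only copies of $f_1$ and $\omega$, so it is $O_B(2^{-\eta J/4})$.
\end{proof}

\begin{lem}\label{densify}
Let $\Psi$ be $\Psi_k$ or the cube system $(x+\iota\cdot h)_{\iota\in\{0,1\}^k}$. Let $\omega\ge1$ be $B$-regular, and let $f_i$ be real with $|f_i|\le\omega$ and $|\Lambda_\Psi(f_1,\ldots,f_m)|\ge\gamma$. Then any one $f_j$ can be replaced by a real function bounded by $1$ so that the new average is $\gg_{B,\gamma}1$.
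\end{lem}

\begin{proof}
Put
\[\mathcal D(y)=\E\Big[\prod_{i\ne j}f_i(L_iv)\ \Big|\ L_jv=y\Big],\]
so that the given average is $\E f_j\mathcal D$. In the variables $y=L_jv$ and $h$, the other forms are $y+L_i'(h)$ with the $L_i'$ distinct and nonzero. Taking independent copies of $h$, we see that $\E f\mathcal D^2$ is an average along a system of $2m-1$ forms, for any $f$. Likewise $\E|\mathcal D|^3$ is at most an average of products of $\omega$ along a system of $3m-3$ forms. So $\E|\mathcal D|^3\ll_B1$.

Cauchy--Schwarz gives $\gamma^2\le\E\omega\cdot\E\omega\mathcal D^2\ll_B\E\omega\mathcal D^2$. Write $\omega=\omega'+\omega''$, where $\|\omega'\|_\infty\ll_{B,J}1$ and $\omega''$ is $B$-regular of level $J$. By Lemma~\ref{strong}, we can choose $J=J(B,\gamma)$ so that $\omega''$ contributes at most half of $\E\omega\mathcal D^2$. Thus $\E\mathcal D^2\gg_{B,\gamma}1$. Since $(\E\mathcal D^2)^2\le\E|\mathcal D|\,\E|\mathcal D|^3$, we get $\E|\mathcal D|\gg_{B,\gamma}1$. Replace $f_j$ by $\operatorname{sgn}\mathcal D$.
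\end{proof}

\begin{pro}\label{inv}
Let $\omega\ge1$ be $B$-regular. Let $f_0,\ldots,f_{k-1}$ be real, with $|f_i|\le\omega$ and $|\Lambda_k(f_0,\ldots,f_{k-1})|\ge\gamma$. For each $i$ there is a nilsequence $F$ with $|F|\le1$ and complexity bounded in terms of $B$ and $\gamma$ such that $|\E f_iF|\gg_{B,\gamma}1$.
\end{pro}

\begin{proof}
Put $f=f_i$. Use Lemma~\ref{densify} to make the other functions bounded by $1$, one at a time. Then \eqref{gvn} gives $\|f\|_{U^k}\gg_{B,\gamma}1$. Now apply Lemma~\ref{densify} repeatedly to the cube system. We obtain functions $g_\iota$ bounded by $1$ and $\gamma_1\gg_{B,\gamma}1$ with
\begin{equation}\label{dual}
\Big|\E_xf(x)\,\E_{h\in\Z_p^k}\prod_{\iota\ne0}g_\iota(x+\iota\cdot h)\Big|\ge\gamma_1.
\end{equation}

Let $\gamma_2>0$. Each $g_\iota$ is within $\gamma_2$, in $U^{2^k}$, of a nilsequence $F_\iota$ with $|F_\iota|\le1$ and complexity bounded in terms of $\gamma_2$. To see this, start with $F_\iota=0$. While the approximation fails, (N1) gives $F'$ with $|F'|\le1$ and $\E(g_\iota-F_\iota)F'\ge c=c(\gamma_2)$. Replace $F_\iota$ by the truncation of $F_\iota+cF'$ to $[-1,1]$. This lowers $\E(g_\iota-F_\iota)^2$ by at least $c^2$, so the process stops after at most $c^{-2}$ steps.

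Choose a Lipschitz function $W\colon\R\to[0,1]$ supported in $[0,1]$ with integral close to $1$ in terms of $\gamma_2$. Then $\tilde F_\iota(n)=W(n/p)F_\iota(n)$ is within $2\gamma_2$ of $g_\iota$ in $U^{2^k}$.

For each \emph{fixed} $x$, apply \eqref{gvn} to the system $(\iota\cdot h)_{\iota\ne0}$. It shows that replacing all $g_\iota$ by $\tilde F_\iota$ changes the inner average in \eqref{dual} by $O(\gamma_2)$. Since $\E|f|\ll_B1$, a suitable $\gamma_2$ gives some $h$ with
\[\Big|\E_xf(x)\prod_{\iota\ne0}\tilde F_\iota(x+\iota\cdot h\bmod p)\Big|\ge\frac{\gamma_1}2.\]
For $0\le x,n<p$ we have $\tilde F_\iota(x+n\bmod p)=\tilde F_\iota(x+n)+\tilde F_\iota(x+n-p)$. So the product agrees on $\Z_p$ with a nilsequence in $x$ of bounded complexity.
\end{proof}

\subsection{Discretization of uniform measures (Step 3)}\label{discrete}
Let $\lambda$ be a $(C,\varepsilon,\eta)$-uniform measure on $[1/3,2/3]$. For $p>100$ and $T\ge64$, define functions on $\Z_p$ by
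\[\lambda_{[p]}(n)=(\lambda*\varphi_p)(n/p),\qquad\lambda_{[p],T}=(\lambda*\varphi_T)_{[p]}.\]
Both are supported in $(p/4,3p/4)$ and have mean $\lambda(\R)$. Cubes and progressions modulo $p$ inside this interval are cubes and progressions in $\Z$.

\begin{lem}\label{sampling}
The functions $\lambda_{[p]}$ and $\lambda_{[p],T}$ are $O(C)$-regular. Their difference is $O(C)$-regular of level $\lfloor\log_2T\rfloor$.
\end{lem}

\begin{proof}
The function $\lambda_{[p],64}$ is bounded by $O(C)$, and
\[\lambda_{[p]}-\lambda_{[p],T}=\sum_{i\ge0}(\lambda*\psi_{2^iT})_{[p]}.\]
For $f=\lambda*\psi_{T'}$ with $T'\ge64$ we have $\|f_{[p]}\|_\infty\le\|f\|_\infty\ll C(T')^\varepsilon$. It therefore suffices to prove $\|f_{[p]}\|_{U^s(\Z_p)}\ll\|f\|_{U^s(\R)}$.

Fix a nonzero smooth $\chi\ge0$ supported in $(-1/4,1/4)$, and put $g(x)=\sum_nf_{[p]}(n)\chi(px-n)$. Suppose that real numbers within $1/4$ of integers form a cube. By the parallelogram relations, both the nearest integers and the remainders form cubes. Hence
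\[\|g\|_{U^s(\R)}=\|f_{[p]}\|_{U^s(\Z_p)}\|\chi\|_{U^s(\R)}.\]
On the other hand,
\[g(x)=\int f(x+y/p)\,\mathcal K(px,y)\,dy,\qquad\mathcal K(t,y)=\sum_{n\in\Z}\chi(t-n)\varphi(n-t-y).\]
The kernel $\mathcal K$ is smooth, $1$-periodic in $t$, and supported in $|y|\le4$. Expand it in an absolutely convergent Fourier series in $t$. The triangle inequality and the invariance properties of $U^s(\R)$ give $\|g\|_{U^s(\R)}\ll\|f\|_{U^s(\R)}$.
\end{proof}

For $0\le i<k$, let $\Psi_{k,i}$ be the system of the $2k-1$ forms
\[x,\qquad x+(j-i)h,\qquad x+(j-i)h'\qquad(0\le j<k,\ j\ne i).\]

\begin{lem}\label{counts}
Let $\Psi$ be $\Psi_k$ or $\Psi_{k,i}$, with $m$ forms in $d$ variables. Let $\lambda_1,\ldots,\lambda_m$ be $(C,\varepsilon,\eta)$-uniform measures on $[1/3,2/3]$.
\begin{itemize}
\item[(a)] The limits
\[\lim_{p\to\infty}\Lambda_\Psi\big((\lambda_1)_{[p]},\ldots,(\lambda_m)_{[p]}\big),\qquad\lim_{T\to\infty}\int_{\R^d}\prod_j(\lambda_j*\varphi_T)(L_jv)\,dv\]
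exist and are equal. Their common value $\Lambda_\Psi(\lambda_1,\ldots,\lambda_m)$ is $O_C(1)$.
\item[(b)] Let $r>0$ and $v_0\in\R^d$. Suppose that $y\mapsto ry+L_jv_0$ sends each $\lambda_j$ to a measure $\lambda_j'$ on $[1/3,2/3]$. Then
\[\Lambda_\Psi(\lambda_1',\ldots,\lambda_m')=r^{d-m}\Lambda_\Psi(\lambda_1,\ldots,\lambda_m).\]
\item[(c)] If $\varepsilon$ is small in terms of $k,C,\eta$, then $\Lambda_k(\lambda)\gg_C1$ for every $(C,\varepsilon,\eta)$-uniform probability measure $\lambda$ on $[1/3,2/3]$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemmas~\ref{forms} and \ref{sampling}, the discrete average in (a) is $O_C(1)$. It changes by $O_C(T^{-\eta/4})$ when each $(\lambda_j)_{[p]}$ is replaced by $(\lambda_j)_{[p],T}$. For fixed $T$ the new average is a Riemann sum, which converges to the integral in (a) as $p\to\infty$. This proves (a). Part (b) follows by changing variables in the integral.

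For (c), suppose $T^\varepsilon\le2$. Then $\lambda_{[p],T}$ has mean $1$ and is bounded by $O(C)$. So \eqref{varn} gives $\Lambda_k(\lambda_{[p],T})\ge c_1$, where $c_1>0$ depends only on $k$ and $C$. First choose $T$ so that the error $O_C(T^{-\eta/4})$ is at most $c_1/2$. Then take $\varepsilon$ so small that $T^\varepsilon\le2$.
\end{proof}

\section{Proofs of the main results}

Section~\ref{finitary} proves a finite form of Theorem~\ref{transfer}, and Section~\ref{limit} passes to the limit. The last two subsections return to continued fractions.

Let $\mu$ be as in Theorem~\ref{transfer}. Apply $x\mapsto(x+1)/3$ to $\mu$ and to its blow-ups, and enlarge $C$ accordingly. Fix $\varepsilon$ as in Lemma~\ref{counts}(c). For every interval $I$ in the hypothesis, Lemma~\ref{counts} gives
\begin{equation}\label{local}
\Lambda_k(\mu|_I)\gg_C|I|^{2-k}\mu(I)^k,\qquad\Lambda_{\Psi_{k,i}}(\mu|_I)\ll_C|I|^{4-2k}\mu(I)^{2k-1}.
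\end{equation}
The measure $\mu|_I$ is itself uniform, with a constant that depends on $I$.

\subsection{A relative Szemer\'edi theorem in $\Z_p$}\label{finitary}

\begin{pro}\label{finite}
For every $\rho>0$ there is $c>0$ such that, for all large primes $p$, every $f$ with $0\le f\le\mu_{[p]}$ and $\E f\ge\rho$ satisfies $\Lambda_k(f)\ge c$.
\end{pro}

\begin{proof}
Suppose not. Along an infinite set of primes there are then functions $u_p\colon\Z_p\to[0,1]$ with
\[\E u_p\mu_{[p]}\ge\rho,\qquad\Lambda_k(u_p\mu_{[p]})\to0.\]
Fix a non-principal ultrafilter $\mathcal U$ containing this set. For a uniformly bounded family $G=(G_p)$ of real functions and an interval $I$, put
\[\langle G\rangle=\lim_{\mathcal U}\E G_p\mu_{[p]},\qquad\langle G\rangle_I=\lim_{\mathcal U}\E G_p(\mu|_I)_{[p]},\qquad\|G\|=\langle G^2\rangle^{1/2}.\]
The seminorm $\|\cdot\|$ gives a Hilbert space after taking the quotient and completing.

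\smallskip
\noindent\emph{Projection onto nilsequences.}
Let $\mathcal N$ be the algebra of families of nilsequences of bounded complexity. Let $u^*$ be the orthogonal projection of $u=(u_p)$ onto the closure of $\mathcal N$. Choose $F^{(n)}\in\mathcal N$ such that $\|u-F^{(n)}\|$ tends to the distance from $u$ to $\mathcal N$. Truncation to $[0,1]$ does not increase $\|u-F^{(n)}\|$, so we may assume $0\le F^{(n)}\le1$. Then $F^{(n)}\to u^*$.

For every interval $I$ and every $G\in\mathcal N$ with $|G|\le1$, we claim that
\begin{equation}\label{orth}
|\langle(u-F^{(n)})G\rangle_I|\le\|u^*-F^{(n)}\|.
\end{equation}
Let $W\colon[0,1]\to[0,1]$ be Lipschitz. Since $GW(\cdot/p)\in\mathcal N$, the right side bounds $|\langle(u-F^{(n)})GW(\cdot/p)\rangle|$. Moreover
\[\E\big|W(\cdot/p)\mu_{[p]}-(\mu|_I)_{[p]}\big|\le\int|W-1_I|\,d\mu+O_W(1/p).\]
Letting $W\to1_I$ in $L^1(\mu)$ proves \eqref{orth}.

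\smallskip
\noindent\emph{Choice of an interval.}
Put $v=v_k(\rho/2)$, and let $\gamma\in(0,\rho/4)$ be small in terms of $k,C,\eta,\rho$. Fix $F=F^{(n_0)}$ with $\|F-u^*\|\le\gamma$. Since $1\in\mathcal N$, we have $\langle F\rangle\ge3\rho/4$. Let $\overline F$ and $\overline F_k$ be the continuous functions given by Lemma~\ref{continuity}.

Take a family of intervals as in the hypothesis of Theorem~\ref{transfer}. By uniform continuity we may take them so short that the following holds: if $\overline F>\rho/2$ at some point of $I$, then
\begin{equation}\label{lowerlocal}
\overline F_k\ge v/2\quad\text{on a neighborhood of }\overline I\times[-|I|,|I|].
\end{equation}

For an interval $I$ of the family, write $\nu=(\mu|_I)_{[p]}$ and $\nu_T=(\mu|_I)_{[p],T}$. Lemma~\ref{sampling} gives $\|\nu-\nu_T\|_{U^{2^k}}\ll_IT^{-\eta}$. So (N2) implies
\begin{equation}\label{nilsmall}
\E(\nu-\nu_T)G\to0\quad(T\to\infty),
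\end{equation}
uniformly in $p$ and in nilsequences $G$ of any given bounded complexity. For fixed $T$ we have $\lim_{\mathcal U}\E F\nu_T=\int\overline F\cdot(\mu|_I*\varphi_T)$. Hence $\langle F\rangle_I=\int_I\overline F\,d\mu$.

We have $\sum_I\langle F\rangle_I=\langle F\rangle\ge3\rho/4$, because the intervals carry $\mu$. The intervals with $\langle F\rangle_I>\frac\rho2\mu(I)$ therefore have total measure at least $\rho/4$, and each of them satisfies \eqref{lowerlocal}. The limits
\[e_I=\lim_{n\to\infty}\langle(F^{(n)}-F)^2\rangle_I\]
exist because $(F^{(n)})$ is Cauchy, and $\sum_Ie_I\le\gamma^2$. So we can fix an interval $I$ of positive measure that satisfies \eqref{lowerlocal} and
\begin{equation}\label{energy}
e_I\le4\gamma^2\mu(I)/\rho.
\end{equation}

\smallskip
\noindent\emph{Counting in $I$.}
We pass from $F\nu_T$ to $F\nu$, then to $F^{(n)}\nu$, and finally to $u\nu$. Each time we change one of the $k$ arguments of $\Lambda_k$ at a time.

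The function $1+\nu+\nu_T$ is regular, uniformly in $T$ and $p$. By Proposition~\ref{inv} and \eqref{nilsmall}, $\Lambda_k(F\nu)-\Lambda_k(F\nu_T)\to0$ as $T\to\infty$, uniformly in large $p$. For fixed $T$,
\[\lim_{\mathcal U}\Lambda_k(F\nu_T)=\iint\overline F_k(x,h)\prod_{j=0}^{k-1}(\mu|_I*\varphi_T)(x+jh)\,dx\,dh.\]
Let $T\to\infty$ and use \eqref{lowerlocal}, Lemma~\ref{counts}(a) and \eqref{local}. We obtain
\begin{equation}\label{c1}
\lim_{\mathcal U}\Lambda_k(F\nu)\ge\frac v2\Lambda_k(\mu|_I)\gg_Cv\,|I|^{2-k}\mu(I)^k.
\end{equation}

Next put $\mathcal D_i(x)=\E_h\prod_{j\ne i}\nu(x+(j-i)h)$, so that $\E\nu\mathcal D_i^2=\Lambda_{\Psi_{k,i}}(\nu)$. Then
\begin{align*}
|\Lambda_k(F^{(n)}\nu)-\Lambda_k(F\nu)|&\le\sum_i\E|F^{(n)}-F|\,\nu\,\mathcal D_i\\
&\le\sum_i\big(\E(F^{(n)}-F)^2\nu\big)^{1/2}\Lambda_{\Psi_{k,i}}(\nu)^{1/2}.
\end{align*}
By \eqref{local} and \eqref{energy},
\begin{equation}\label{c2}
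\limsup_{n\to\infty}\lim_{\mathcal U}|\Lambda_k(F^{(n)}\nu)-\Lambda_k(F\nu)|\ll_C\gamma\rho^{-1/2}|I|^{2-k}\mu(I)^k.
\end{equation}

Finally, apply Proposition~\ref{inv} with $\omega=1+\nu$. The nilsequences it supplies for the various $p$ have bounded complexity, so they form an element of $\mathcal N$. Hence \eqref{orth} gives
\begin{equation}\label{c3}
\lim_{n\to\infty}\lim_{\mathcal U}|\Lambda_k(u\nu)-\Lambda_k(F^{(n)}\nu)|=0.
\end{equation}

The implied constants in \eqref{c1} and \eqref{c2} do not depend on $I$ or $F$. If $\gamma$ was chosen small enough, then \eqref{c1}--\eqref{c3} give $\lim_{\mathcal U}\Lambda_k(u\nu)>0$. Since $\nu\le\mu_{[p]}$, this contradicts the choice of $u$.
\end{proof}

\subsection{Proof of Theorem~\ref{transfer}}\label{limit}
Let $\mu(A)\ge\rho$. Take a compact $A'\subset A$ with $\mu(A')\ge\rho/2$, and put $f=(\mu|_{A'})_{[p]}$, extended by zero to $\Z$. Let $\Sigma_p$ be the measure on $\R^2$ that gives mass $p^{-2}\prod_jf(n+jl)$ to the point $(n/p,l/p)$, for $n,l\in\Z$.

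The total mass of $\Sigma_p$ is $\Lambda_k(f)$. It is $O_C(1)$ by Lemma~\ref{counts}. By Proposition~\ref{finite} it is at least a constant $c_0>0$ that does not depend on $A$. Any weak limit point $\Sigma$ therefore has mass at least $c_0$. Since $A'$ is compact, $\Sigma$ is supported on pairs $(x,h)$ with $x+jh\in A'$ for $0\le j<k$.

It remains to discard small differences. Let $0<r<1/64$. Let $W$ be the tent function on $\R/\Z$ of height $2$ supported in $[-2r,2r]$. Then
\[\Sigma_p(|h|<r)\le\E_{n,l}W(l/p)\prod_j\mu_{[p]}(n+jl).\]
The Fourier coefficients of $W$ are nonnegative and have sum $2$. A character of $l$ is a product of a character of $n$ and a character of $n+l$, and multiplication by characters preserves regularity. By Lemmas~\ref{forms} and \ref{sampling}, replacing $\mu_{[p]}$ by $\mu_{[p],T}$ therefore costs $O_C(T^{-\eta/4})$. Take $T=1/r$ and use $\mu_{[p],T}\ll_CT^\varepsilon$. This gives
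\[\Sigma(|h|<r)\ll_Cr^{\eta/4}+r^{1-k\varepsilon}.\]
So there is $r_0>0$, independent of $A$, with
\begin{equation}\label{gap}
\Sigma(|h|\ge r_0)\ge c_0/2.
\end{equation}
Reversing a progression if $h<0$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{main}}
Take $s$ from Theorem~\ref{transfer}, and put $\eta=\min(\eta_s/2,1/2)$. Suppose $2(1-\delta)\le\eta$. By Lemma~\ref{frostman} and \eqref{decaytheta}, the measure $\mu_S$ and its blow-ups on the intervals $I_w$ with $w\in S^n$ are $(C,2(1-\delta),\eta)$-uniform. Here $C$ depends only on $k$. For each $n$ the interiors of these intervals are disjoint and carry $\mu_S$, and their lengths tend to zero uniformly as $n\to\infty$.

Let $\varepsilon$ be given by Theorem~\ref{transfer} for this $C$ and $\eta$. Choose $\delta_k\in(1-1/k,1)$ with $2(1-\delta_k)\le\min(\varepsilon,\eta)$. Then (a) follows.

For (b), let $S$ be finite. As above, we place $K=K_S$ in $[1/3,2/3]$. Implied constants may now depend on $S$. We claim that the measure $\Sigma$ of Section~\ref{limit} gives mass $O(r^\beta)$ to each open square of side $r\le1$.

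Let $(x,h)$ be the center of the square. For each $j$, the part of $K$ within $kr$ of $x+jh$ is covered by $O(1)$ intervals $I_w$ that meet it, each of length $\asymp r$ and measure $\asymp r^\delta$. So the mass of the square is at most a sum of $O(1)$ terms
\[\Lambda_k(\mu|_{I_{w_0}},\ldots,\mu|_{I_{w_{k-1}}}).\]
For a large constant $C'$, the map $y\mapsto\frac12+(y-x-jh)/(C'r)$ sends the normalization of $\mu|_{I_{w_j}}$ to an $(O(1),\varepsilon,\eta)$-uniform measure on $[1/3,2/3]$. By Lemma~\ref{counts}(a) and (b), each term is $O(r^{2-k}r^{k\delta})=O(r^\beta)$. This proves the claim. Together with \eqref{gap} and the mass distribution principle, it gives $\mathcal H^\beta_\infty(\AP_k(A))\gg c_0$.

For the upper bound, note that $\mu*\varphi_T\gg T^{1-\delta}$ within distance $1/(2T)$ of $K$. By Lemma~\ref{counts}(a), the $1/(2kT)$-neighborhood of $\AP_k(K)$ has area $O(T^{-k(1-\delta)})$ for large $T$. So $\AP_k(K)$ is covered by $O(T^\beta)$ squares of side $1/T$, and $\mathcal H^\beta(\AP_k(K))<\infty$. \qed

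\subsection{Proof of Corollary~\ref{integers}}
For $n\in B$, the interval $[(n-2)/q,(n+2)/q]$ has $\mu_S$-measure $\gg q^{-\delta}$. By pigeonholing, there is an interval $J\subset[-2,2]$ of length $1/4$ such that $A=K_S\cap q^{-1}(B+J)$ has measure $\gg\rho$.

Suppose that the points $(n_j+e_j)/q$, with $n_j\in B$ and $e_j\in J$, form a progression. Then $|n_{j-1}-2n_j+n_{j+1}|\le1/2$, so the $n_j$ form a progression too. Thus $\AP_k(A)$ is covered by squares of side $O(1/q)$, one for each progression in $B$. By Theorem~\ref{main}(b), there are $\gg_\rho q^\beta$ such progressions. Only $O(q^\delta)$ of them are trivial, and $\beta>\delta$. \qed

\appendix
\section{Weak limits of nilsequences}

This appendix proves Lemma~\ref{continuity}. We use the factorization theorem of Green and Tao \cite{GT12} in its ultralimit form \cite[Appendix~D]{GTZ}. Let $G/\Gamma$ be a filtered nilmanifold and let $g_p\colon\Z^d\to G$ be polynomial sequences. The theorem gives a rational subgroup $G'$ and factorizations $g_p=e_pg_p'\gamma_p$ with the following properties along $\mathcal U$.
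\begin{itemize}
\item $e_p(\lfloor py\rfloor)$ converges uniformly for $y\in[-1,1]^d$ to a continuous function $e(y)$.
\item $\gamma_p(n)\Gamma$ is a fixed periodic sequence of rational points.
\item $g_p'$ takes values in $G'$. For every subgroup $\Gamma'$ of finite index in $G'\cap\Gamma$, it equidistributes in $G'/\Gamma'$ on each residue class within each box in $[-p,p]^d$ whose sides are comparable to $p$.
\end{itemize}

\subsection{Proof of Lemma~\ref{continuity}}
Both functions in the lemma have the form $\Phi_p(g_p(\lfloor py\rfloor)\Gamma)$ with $g_p$ polynomial. For the first, $d=1$. For the second, $d=2$ and the nilmanifold is a $k$-fold product. Along $\mathcal U$ the nilmanifold is fixed, and $\Phi_p$ converges uniformly to a Lipschitz function $\Phi$ by the Arzel\`a--Ascoli theorem.

Consider a residue class on which $\gamma_p(n)\Gamma=\gamma_0\Gamma$. The group $\Gamma'=G'\cap\Gamma\cap\gamma_0\Gamma\gamma_0^{-1}$ has finite index in $G'\cap\Gamma$. Dividing $[-1,1]^d$ into small boxes, we see that the weak limit along this class is
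\[y\longmapsto\int_{G'/\Gamma'}\Phi\big(e(y)g\gamma_0\Gamma\big)\,dg.\]
This function is continuous. The full weak limit is its average over finitely many residue classes, so it is continuous too.

Now suppose $\overline F(x)>\rho$. For small $r>0$, apply \eqref{varn} to the restriction of $F_p$ to $[p(x-r),p(x+r)]$. Every progression in this interval has difference at most $pr$ in absolute value. So the mean of $\overline F_k$ over $[x-r,x+r]\times[-r,r]$ is at least $v_k(\rho)$. Let $r\to0$. \qed

\end{document}
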